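\documentclass[10pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{A lower bound on the diameter of congruent tiles of a sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Problem 60 of the Scottish Book, posed by Ruziewicz, asks whether the sphere can be tiled by congruent pieces of arbitrarily small diameter. We settle the convex case: it cannot, whether or not the tiles meet edge to edge. More generally, for a tile with piecewise smooth boundary we bound the diameter from below in terms of the number of reflex corners. We also prove that, however many corners the tile has, the number of tiles is bounded in terms of the largest number of neighbours of a tile. In particular, $N$ such congruent tiles cannot have diameter $O(N^{-1/2})$. The problem for unrestricted tiles remains open.
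\end{abstract}

\section{Introduction}

\subsection{Small congruent tiles in the plane}

The Euclidean plane can be tiled by congruent squares of any size. The hyperbolic plane has no similarities, but it too has arbitrarily small congruent tiles. In the half-plane model, take the images of the brick $[0,\varepsilon]\times[1,1+\varepsilon]$ under the maps $z\mapsto(1+\varepsilon)^i(z+j\varepsilon)$, where $i,j\in\mathbb Z$. So nonzero curvature alone does not exclude small tiles. Notice that in this example corners of tiles lie inside sides of other tiles.

\subsection{Tilings}

Throughout, $S$ is the unit sphere in $\mathbb R^3$ and distances are spherical.

\begin{definition}
A \emph{tiling} of $S$ by a closed topological disk $T$ is a finite family of congruent copies of $T$, called \emph{tiles}, which cover $S$ and have disjoint interiors. Reflected copies are allowed. Two tiles are \emph{neighbours} if they have a common point.
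\end{definition}

We write $N$ for the number of tiles, $d$ for the diameter of $T$ and $A=4\pi/N$ for its area.

\begin{definition}
The disk $T$ is a \emph{curved polygon} if its boundary consists of finitely many regular $C^2$ arcs meeting at interior angles in $(0,2\pi)$. A \emph{corner} is a boundary point with angle different from $\pi$. It is \emph{reflex} if the angle exceeds $\pi$.
\end{definition}

Every simple spherical polygon is a curved polygon. We never assume that a tiling is edge to edge.

\subsection{Tilings of spheres}

Ruziewicz asked whether, for every $\varepsilon>0$, the sphere can be divided into finitely many congruent closed connected regions of diameter less than $\varepsilon$ with disjoint interiors \cite[Problem 60]{scottish}. He proposed three versions, in which the boundaries are polygons, curves of finite length, or sets of measure zero. The question also appears in \cite[Section C8]{cfg}. W.~Kuperberg raised it again, together with its variant for convex tiles \cite{kup}.

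The mirrors of the icosahedron cut $S$ into $120$ triangles of diameter $0.652\ldots$. Lunes show that $N$ can be arbitrarily large, even for convex tiles. Thus the diameter cannot be bounded from below through the area.

Most earlier work aims at classification. Edge-to-edge tilings by congruent triangles were classified by Ueno and Agaoka \cite{ua}, following Sommerville and Davies. Quadrilaterals and pentagons were treated in a long series of papers by several authors; see Cheung, Luk and Yan \cite{cly4,cly5} and the references there. Without the edge-to-edge condition there are results for special shapes, such as Dawson's for isosceles triangles \cite{dawson}. To our knowledge, no positive lower bound on the diameter of a general convex tile was known.

Our starting point is \'Agoston's proof that a large sphere has no nice $7$-colouring \cite{ag}. There the local rules force a flat structure wherever the tiling is regular, while Euler's formula leaves a curvature of exactly $12$ units, and the two are shown to be incompatible on a large sphere. We look for the same conflict, with congruence supplying the local rules. The new difficulty is that the rules depend on the unknown tile, so there is no fixed list of them and no single grid to compare with.

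Linear equations between the angles at vertices are a standard tool for tilings. The closest use we know of is Rao's reduction for convex pentagons in the plane \cite{rao}, which relies on the vertex types of positive density. The cutting process of Section~\ref{sec:words} is in the spirit of Makanin's work on word equations \cite{mak}. We use no results from these two papers.

\section{The new result}

\begin{theorem}\label{thm:convex}
If $S$ is tiled by a convex disk, then $d>10^{-17}$.
\end{theorem}

Convexity can be weakened considerably.

\begin{theorem}\label{thm:reflex}
For every $r\ge0$ there is $c(r)>0$ such that if $S$ is tiled by a curved polygon with at most $r$ reflex corners, then $d\ge c(r)$.
\end{theorem}

In the third theorem the number of corners is not restricted at all.

\begin{theorem}\label{thm:neighbours}
For every $D$ there is $f(D)$ such that if $S$ is tiled by a curved polygon and every tile has at most $D$ neighbours, then $N\le f(D)$. Consequently $d\sqrt N\to\infty$ along every sequence of tilings by curved polygons with $N\to\infty$.
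\end{theorem}

Here is the plan. Every point where corners meet gives an integer equation for the angles of $T$. The average of these equations differs by only $4\pi/N$ from the equation saying that $T$ has the angle sum of a flat polygon. We collect equations with small coefficients one at a time. Integrality lets us discard the error $4\pi/N$, and we end with an exact expression for $A$ as a positive combination of angles with bounded denominators. So some angle is at most a constant times $A$, and a convex tile with such an angle is long. For Theorem~\ref{thm:reflex} we use blocks of consecutive angles in place of single angles. For Theorem~\ref{thm:neighbours} we read the boundary of $T$ as a word, and show that only boundedly many different angles can occur where three or more tiles meet.

\subsection{Converting the problem to a problem on integer vectors}

Let $S$ be tiled by a curved polygon $T$ with $k$ corners, of angles $\alpha_1,\dots,\alpha_k$. For each tile fix a congruence from $T$ onto it, so that its corners are numbered. A \emph{node} is a point that is a corner of some tile.

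At any boundary point, the angles of the tiles containing it add up to $2\pi$. Hence a boundary point that is not a node lies in exactly two tiles, which share their boundary near it. A node is a corner of all the tiles containing it, with at most one exception.

For a node $v$, let $n_i(v)$ be the number of tiles whose $i$th corner is $v$. Put $h(v)=1$ if there is an exceptional tile at $v$, and $h(v)=2$ otherwise. Define the following vectors of $\mathbb R^{k+1}$:
\begin{align*}
x_v&=(n_1(v),\dots,n_k(v),-h(v)), & a&=(\alpha_1,\dots,\alpha_k,\pi),\\
\tau&=(1,\dots,1,2-k), & e&=(0,\dots,0,1).
\end{align*}

\begin{lemma}\label{lem:gb}
We have $\langle x_v,a\rangle=0$ for every node, $\langle\tau,a\rangle=A$, and
\[
\sum_v x_v=N\tau-4e.
\]
\end{lemma}

\begin{proof}
The first equation is the angle sum at $v$.

The integral of the geodesic curvature along the boundary, taken with respect to the inner normal, is the same for all tiles. The sum of these integrals is $0$, since every boundary arc is counted from both sides. So each integral is $0$, and the Gauss--Bonnet formula gives
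\[
A=2\pi-\sum_{i=1}^k(\pi-\alpha_i)=\langle\tau,a\rangle.
\]

The two sides of the last equation agree in the first $k$ coordinates. Both are orthogonal to $a$, because $NA=4\pi$. So they agree in the last coordinate too.
\end{proof}

If $k=0$, then $A=2\pi$ and $N=2$. The theorems are trivial when $N=2$, so from now on $N>2$ and $k\ge1$.

\begin{lemma}\label{lem:corners}
If $T$ has $r$ reflex corners, then $k\le2r+5$.
\end{lemma}

\begin{proof}
The node $v$ lies in $q(v)=\sum_in_i(v)+2-h(v)$ tiles. By Lemma~\ref{lem:gb},
\begin{equation}\label{eq:euler}
\sum_v(q(v)-2)=2N-4.
\end{equation}
At $v$, the number of non-reflex corners minus the number of reflex corners is at most $3(q(v)-2)$. Indeed, it is $0$ if $q(v)=2$, and it never exceeds $q(v)$. Summing over the nodes gives $N(k-2r)\le6N-12$.
\end{proof}

We will use the universal chord theorem of L\'evy and Hopf \cite{hopf}: if a compact connected set in the plane has a horizontal chord of length $c$, then it has one of length $c/m$ for every positive integer $m$. Here a chord is a segment whose two endpoints are in the set.

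\begin{lemma}\label{lem:rotation}
Suppose that $d<\pi$, and that a tile $Q$ is mapped to another tile by a rotation through an angle $\theta>0$ about a point $v\in\partial Q$. Then $A\le\theta(1-\cos d)$.
\end{lemma}

\begin{proof}
On the universal cover of $S\setminus\{v,-v\}$, take the longitude about $v$ as the horizontal coordinate, and $1-\cos\rho$ as the vertical one, where $\rho$ is the distance from $v$. These coordinates preserve area. The interior of $Q$ is simply connected and avoids $\pm v$, so it lifts to a connected open set $\Omega\subset\mathbb R\times[0,1-\cos d]$ of area $A$.

The two tiles have disjoint interiors, so $\Omega$ has no horizontal chord of length $\theta$. Applying the chord theorem to paths in $\Omega$, we see that it has none of length $m\theta$ for any positive integer $m$. Hence each horizontal section of $\Omega$ maps injectively to $\mathbb R/\theta\mathbb Z$, and has measure at most $\theta$.
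\end{proof}

Call $2k+1$ tiles a \emph{block} at the node $v$ if they are consecutive around $v$ and each has a corner at $v$.

\begin{lemma}\label{lem:block}
If $d<\pi$, the angles of a block at $v$ add up to at least $A/(1-\cos d)$.
\end{lemma}

\begin{proof}
Two tiles of the block have the same corner at $v$ and are images of $T$ under congruences of the same orientation. They differ by a rotation about $v$ through an angle at most the total angle of the block. Now use Lemma~\ref{lem:rotation}.
\end{proof}

\subsection{The reworded problem}

We write $|x|$ for the sum of the absolute values of the coordinates of a vector $x$. If the columns of a matrix are nonzero integer vectors, then every minor is, in absolute value, at most the product of the norms of the columns.

\begin{theorem}\label{thm:cone}
Let $g,b\ge1$ and $\Theta>0$. Let $\mathcal G\subset\mathbb Z^{k+1}$ contain $e$, and suppose that

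1) every $\gamma\in\mathcal G$ satisfies $|\gamma|\le g$ and $\langle\gamma,a\rangle\ge\Theta$;

2) every $x_v$ is a nonnegative combination of $\mathcal G$ plus a vector of norm at most $b$.

\noindent Then $A\ge\Theta/B$, where $B=g^{k+1}\Lambda^{2^k-1}$ and $\Lambda=(kb+2)g^k$.
\end{theorem}

\begin{proof}
We select linearly independent vectors $z_1,z_2,\dots$ among the $x_v$, keeping
\begin{equation}\label{eq:product}
P_j:=|z_1|\cdots|z_j|\le\Lambda^{2^j-1}.
\end{equation}
We start with $j=0$ and $P_0=1$. Given $z_1,\dots,z_j$, let $L$ be their span, and let $K$ be the cone of all sums of a vector of $L$ and a nonnegative combination of $\mathcal G$. There are two cases.

\medskip
{\bf Case 1:} $\tau\notin K$.

We first find an integer vector $y$, with coordinates of absolute value at most $H=P_jg^k$, such that
\[
\langle y,x\rangle\ge0\quad\text{for all }x\in K,\qquad \langle y,\tau\rangle\le-1.
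\]
Extend $z_1,\dots,z_j$ by vectors of $\mathcal G$ to a basis of the span of $K$. Extend this by standard unit vectors to a basis of $\mathbb R^{k+1}$.

If $\tau$ is outside the span of $K$, omit an added unit vector at which $\tau$ has a nonzero coefficient. The other $k$ basis vectors span a hyperplane containing $K$ but not $\tau$. If $\tau$ is in the span of $K$, it violates the inequality of some facet of $K$ within that span. The span of this facet has a basis consisting of $z_1,\dots,z_j$ and vectors of $\mathcal G$. Together with all the added unit vectors, these are $k$ vectors spanning a hyperplane that has $K$ on one side and $\tau$ strictly on the other.

In both situations the signed $k\times k$ minors of the $k$ vectors form an integer normal vector of the hyperplane, with coordinates bounded by $H$. With the right sign, this is $y$.

Since $e\in K$, Lemma~\ref{lem:gb} gives
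\[
\sum_v\langle y,x_v\rangle=N\langle y,\tau\rangle-4\langle y,e\rangle\le-N.
\]
A node with $x_v\in L$ contributes $0$ to this sum. By condition 2, any other node contributes at least $-bH$. So at least $N/(bH)$ nodes have $x_v\notin L$. The tiles have $kN$ corners altogether, so at most $kbH$ corners meet at one of these nodes. Let $z_{j+1}$ be its vector. Then
\[
|z_{j+1}|\le kbH+2\le\Lambda P_j.
\]
Thus $P_{j+1}\le\Lambda P_j^2$, and \eqref{eq:product} holds for $j+1$.

\medskip
{\bf Case 2:} $\tau\in K$.

All the $z_i$ are orthogonal to $a$, so we reach this case with some $j\le k$. By Carath\'eodory's theorem for cones, applied modulo $L$, we can write
\[
\tau=\sum_{i=1}^jc_iz_i+\sum_{i=1}^m\varphi_i\gamma_i,\qquad \varphi_i>0,\quad\gamma_i\in\mathcal G,
\]
where $z_1,\dots,z_j,\gamma_1,\dots,\gamma_m$ are linearly independent. By Cramer's rule, each $\varphi_i$ is a fraction with denominator at most $P_jg^{k+1}\le B$. Taking the scalar product with $a$ gives
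\[
A=\sum_{i=1}^m\varphi_i\langle\gamma_i,a\rangle.
\]
As $A>0$, we have $m\ge1$. Therefore $A\ge\Theta/B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
We may assume that $d<1$. A tile is separated from each other tile by a great circle. The interior of the intersection of the corresponding hemispheres meets no other tile, so this intersection is the tile itself. Thus $T$ is a convex polygon, and $k\le5$ by Lemma~\ref{lem:corners}.

Let $\alpha$ be the smallest angle of $T$. Apply Theorem~\ref{thm:cone} with the standard unit vectors as $\mathcal G$, and with $g=1$, $b=2$ and $\Theta=\alpha$. It gives $A\ge12^{-31}\alpha$. On the other hand, $T$ lies in a sector of angle $\alpha$ and radius $d$, so
\[
A\le\alpha(1-\cos d)\le\alpha d^2/2.
\]
Hence $d^2\ge2\cdot12^{-31}>10^{-34}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reflex}]
We may assume that $d<\pi$. To each block assign the vector that counts its corners of each of the $k$ kinds and has last coordinate $0$. Let $\mathcal G$ consist of these vectors and $e$.

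The corners at a node are consecutive around it, so they split into blocks with at most $2k$ corners left over. By Lemma~\ref{lem:block}, Theorem~\ref{thm:cone} applies with
\[
g=2k+1,\qquad b=2k+2,\qquad\Theta=\min\Bigl\{\pi,\frac{A}{1-\cos d}\Bigr\}.
\]
Since $A\le2\pi(1-\cos d)$, either value of $\Theta$ yields $1-\cos d\ge1/(2B)$. By Lemma~\ref{lem:corners}, $B$ is bounded in terms of $r$.
\end{proof}

\subsection{Tiles with arbitrarily many corners}\label{sec:words}

Now suppose that every tile has at most $D$ neighbours. In this section \emph{bounded} means bounded in terms of $D$ only.

\medskip
\noindent{\bf Edges and words}
\medskip

A \emph{vertex} is a point lying in at least three tiles. Every vertex is a node. Every tile has a vertex, since otherwise it would share its whole boundary with one other tile and $N$ would be $2$. The vertices cut the boundaries into \emph{edges}, each of which separates two tiles. An edge may contain many corners.

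A tile $Q$ has at most $E=2D$ edges. To see this, walk around $Q$ just outside it, and list the tiles passed. The listed tile changes at least once at each vertex. By the Jordan curve theorem, the list contains no pattern $Q'\dots Q''\dots Q'\dots Q''$ with $Q'\ne Q''$. A sequence on $D$ symbols with no such pattern and no two equal consecutive terms has length at most $2D-1$ \cite{ds}.

The nodes cut the boundaries into finitely many segments. Their lengths satisfy homogeneous linear equations with integer coefficients, which say that the part between two given consecutive corners has the same length on all tiles. These equations have a positive solution, and hence a positive integer solution. Divide each segment into as many steps as this solution prescribes.

On each tile, label the division points by $\pi$ minus the angle of the tile there. So only corners get a nonzero label. All tiles now carry the same cyclic word $w$, read in the direction inherited from $T$. The word of an edge on a tile, or of several consecutive edges, includes the labels at both ends.

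The angles of the two tiles along an edge add up to $2\pi$ inside the edge, and to less than $2\pi$ at its ends. This gives the following property.

\begin{quote}
$(*)$ Take the two words of an edge. Negate one of them, and reverse it if it is read in the opposite direction. Then the two words agree except in their first and last letters, and they differ in both of these.
\end{quote}

For a word $U$ indexed by the integers, $U[p,q]$ denotes its factor from position $p$ to position $q$ inclusive. A \emph{progression} of $U$ is a set $\{p,p+\delta,\dots,p+j\delta\}$ such that $U[p,p+j\delta]$ has period $\delta$. Single points are progressions. All points of a progression carry the same letter.

A \emph{form} is a triple $(u,x,v)$ of nonempty words in which $u$ and $v$ are not longer than $x$. Its \emph{size} is the length of $x$, and its \emph{infinite word} is $\dots uuxvv\dots$. A finite word \emph{has} this form if it equals $u^ixv^j$ for some $i,j\ge0$.

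We use the theorem of Fine and Wilf \cite{fw}: a word of length at least $\delta+\delta'$ with periods $\delta$ and $\delta'$ has period $\gcd(\delta,\delta')$.

\begin{lemma}\label{lem:breaks}
Let $U,U'$ be words indexed by the integers, let $\ell\ge0$, and let $I,I'$ be intervals of at most $\lambda(\ell+1)$ integers. Consider the positions $q\in I$ for which some $q'\in I'$ satisfies
\[
U[q-\ell,q-1]=U'[q'-\ell,q'-1],\qquad U[q]\ne U'[q'].
\]
They are covered by a number of progressions of $U$ that is bounded in terms of $\lambda$.
\end{lemma}

\begin{proof}
For $\ell<100$ use single points. Otherwise cover $I$ and $I'$ by intervals of $h=\lfloor\ell/10\rfloor$ integers. After shifting the indices, it suffices to show that three progressions are enough when $I=I'=[0,h-1]$.

Call $\sigma=q'-q$ the shift of the pair $(q,q')$, so that $|\sigma|<h$. We have $U[i]=U'[i+\sigma]$ for all $i$ in $J=[-9h,-1]$, and $q$ is the first $i\ge0$ for which this equality fails. So $\sigma$ determines $q$, and we may assume that at least two shifts occur.

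If $\sigma<\sigma'$ both occur, then $U$ has period $\sigma'-\sigma<2h$ on $J$. By the theorem of Fine and Wilf, the greatest common divisor $\delta$ of all these differences is a period of $U$ on $J$. Let $V$ be the infinite word of period $\delta$ that agrees with $U$ on $J$. The word $V'[i]=V[i-\sigma]$ is the same for all occurring shifts $\sigma$. It agrees with $U'$ on each interval $J+\sigma$, and all these intervals contain $-h$.

Let $t$ be the first position from $-h$ on where $U$ differs from $V$. Define $t'$ in the same way for $U'$ and $V'$. The value $\infty$ is allowed, but not both are infinite, because $q$ exists. Unless $t=t'-\sigma$, which happens for at most one shift, we have $q=\min\{t,t'-\sigma\}$. So, apart from at most two values, $q=t'-\sigma<t$. These remaining values are congruent modulo $\delta$ and lie in an interval on which $U=V$. Hence they lie in one progression.
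\end{proof}

\begin{lemma}\label{lem:forms}
Let $\mathcal P,\mathcal Q$ be progressions of $U$. There are at most $12$ forms such that every word $U[p,q]$ with $p\in\mathcal P$, $q\in\mathcal Q$ and $p\le q$ has one of them.
\end{lemma}

\begin{proof}
Discarding unused points, we may assume that $\min\mathcal P\le\min\mathcal Q$ and $\max\mathcal P\le\max\mathcal Q$. Let $\delta,\delta'$ be the differences of the two progressions. Put $p_1=\max\mathcal P$ and $q_0=\min\mathcal Q$.

If $p_1\le q_0$, all the words are $u^iU[p_1,q_0]v^j$ with fixed $u$ and $v$.

If $p_1-q_0\ge\delta+\delta'$, then $U[q_0,p_1]$ has period $\gcd(\delta,\delta')$. This factor contains a full period of each progression, so $U[\min\mathcal P,\max\mathcal Q]$ has the same period. All the words are then $u^ix$ with fixed nonempty $u$ and $x$.

In the remaining case assume by symmetry that $\delta\ge\delta'$. At most two points of $\mathcal P$ exceed $q_0$. The first case applies to the rest of $\mathcal P$. It also applies to each of these two points, paired with the part of $\mathcal Q$ that is not to its left.

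We have at most three families $u^ixv^j$, each with $x$ nonempty. Split each into four, according to whether $i$ and $j$ vanish. For a positive exponent, move one copy of $u$ or $v$ into $x$. For a zero exponent, replace the unused word by a single letter. This gives the forms.
\end{proof}

\begin{lemma}\label{lem:labels}
The number of different labels at vertices is bounded.
\end{lemma}

\begin{proof}
We run a process that keeps a growing list $\mathcal F$ of forms. On each tile, some edges are \emph{finished}, and the others are grouped into \emph{active arcs} of consecutive edges. The two sides of an edge are treated separately. We maintain two conditions.

1) Each active arc is assigned a form in $\mathcal F$ that its word has.

2) If the word of a finished edge has $n$ letters, then it is a factor of the infinite word of a form in $\mathcal F$ of size at most $En$.

The \emph{type} of an active arc consists of its assigned form and its number of edges.

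\medskip
\emph{The start.} Put $(w,w,w)$ in $\mathcal F$. Let $U$ be its infinite word and $s$ its size. On each tile finish an edge with the most steps. Its word is $U[p,q]$, where $1\le p\le s$ and $s/E\le q-p\le s$.

The other side of this edge is also read in $U$. By $(*)$, Lemma~\ref{lem:breaks} applies with $\ell=\lceil s/E\rceil-1$, where $U'$ is the negative of $U$ or the reverse of that negative. So $q$ lies in one of boundedly many progressions. By symmetry, the same holds for $p$, and hence for $p+s$. The rest of the boundary, if it contains an edge, becomes an active arc with word $U[q,p+s]$. Lemma~\ref{lem:forms} provides boundedly many forms for these arcs, and we add them to $\mathcal F$.

\medskip
\emph{A step.} Among the types of active arcs, choose one whose form $F=(u,x,v)$ has the largest size $s$. Index its infinite word $U$ so that $x=U[1,s]$. Each arc of this type is read on an interval of $U$ that contains $[1,s]$ and ends at a position $t=s+j|v|$ with $j\ge0$. Here $|v|$ is the length of $v$.

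In each such arc, finish an edge $U[p,q]$ that contains at least $s/E$ positions of $[1,s]$. If it has $n$ letters, then $s\le En$, so condition 2 is kept. The parts of the arc before and after this edge become active arcs, provided that they contain an edge. We must find forms for them.

The other side of the chosen edge is a factor of the infinite word of some $F'\in\mathcal F$ of size $s'\le En$. If that side is finished, this is condition 2. If it is active, it follows from the maximality of $s$. Fix $F'$ and the relative direction of reading, for which there are at most $2|\mathcal F|$ choices. Let $U'$ be the infinite word of $F'$, transformed as in $(*)$. Put
\[
\ell=\max\bigl\{0,\lceil\max\{s,s'\}/E\rceil-2\bigr\},
\]
so that $\ell\le n-2$ and $s,s'\le E(\ell+2)$. By $(*)$, there is a position $q'$ with
\[
U[q-\ell,q-1]=U'[q'-\ell,q'-1],\qquad U[q]\ne U'[q'].
\]

We have $q\ge1$. As long as $q>s+\ell+|v|$, we can decrease both $q$ and $t$ by $|v|$ without changing $U[q-\ell,t]$. So we may take $q\in[1,2s+\ell]$. In the same way, using the periods of the two tails of $U'$, we may move $q'$ into a fixed interval of length $3s'+\ell$ without changing $U'[q'-\ell,q']$.

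Lemma~\ref{lem:breaks} now puts $q$ in one of boundedly many progressions. In particular, the label $U[q]$ takes boundedly many values. The positions $t$ lie in two progressions, one for $j=0$ and one for $j\ge1$. By Lemma~\ref{lem:forms}, boundedly many forms suffice for the words $U[q,t]$. As $p\le s$, the left end is handled symmetrically. We add all these forms to $\mathcal F$, which restores condition 1.

\medskip
\emph{The number of steps.} A step adds at most a bounded multiple of $|\mathcal F|$ forms, and the same bound holds for the new labels at ends of finished edges. So there is $C=C(D)$ such that after $j$ steps there are at most $C^{j+1}$ forms and at most $C^{j+1}$ such labels.

Let $\nu_i$ be the number of types of active arcs with $i$ edges. A step removes one type and creates only types with fewer edges. Thus $(\nu_E,\dots,\nu_1)$ decreases lexicographically, and after $j$ steps its entries lie in $[0,C^{j+1}]$. The sequences of integer vectors with these two properties form a finitely branching tree that depends only on $D$. It has no infinite branch, because the lexicographic order is a well-order. By K\H{o}nig's lemma it is finite.

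So after a bounded number of steps all edges are finished, and boundedly many labels occur at their ends.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:neighbours}]
Let $\beta_1,\dots,\beta_m$ be the different absolute values of nonzero labels at vertices. By Lemma~\ref{lem:labels}, $m$ is bounded. For a vertex $v$, define $\xi_v\in\mathbb Z^{m+1}$ as follows. For $i\le m$, its $i$th coordinate is the number of labels $\beta_i$ at $v$ minus the number of labels $-\beta_i$ there. Its last coordinate is $2-q(v)$, where $q(v)\le D+1$ is the number of tiles at $v$.

These vectors have bounded norm. They are orthogonal to $(\beta_1,\dots,\beta_m,\pi)$, because the labels at $v$ add up to $(q(v)-2)\pi$. So their span $L$ belongs to a finite family of subspaces depending only on $D$, and it does not contain $(0,\dots,0,1)$.

Let $t_i$ be the number of letters $\beta_i$ in $w$ minus the number of letters $-\beta_i$. Labels inside edges cancel in pairs. Together with \eqref{eq:euler}, this gives
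\[
\frac1N\sum_v\xi_v=\Bigl(t_1,\dots,t_m,-2+\frac4N\Bigr)\in L.
\]
Each tile has at most $E$ vertices, so the integers $t_i$ satisfy $|t_i|\le E$. Hence the data $m,L,t_1,\dots,t_m$ range over a finite set depending only on $D$. Since $(0,\dots,0,1)\notin L$, these data determine $4/N$. This proves that $N$ is bounded.

Finally, a tile and all its neighbours lie in a cap of radius $2d$. Its area is at most $4\pi d^2=Nd^2A$, so a tile has at most $Nd^2$ neighbours. Thus a bound on $Nd^2$ gives a bound on $N$.
\end{proof}

\section{Concluding remarks}

\begin{remark}
Theorem~\ref{thm:neighbours} must count neighbours that touch at a single point. In the tiling by $N$ lunes, each tile shares an edge with only two others.
\end{remark}

\begin{remark}
In a nice colouring in the sense of \cite{ag}, tiles have diameter less than $1$ and tiles of the same colour are more than $1$ apart. The neighbours of a tile then have different colours. So Theorem~\ref{thm:neighbours} shows that for any fixed number of colours, a large enough sphere has no nice colouring whose tiles are congruent curved polygons. In the plane, congruent hexagons and seven colours suffice.
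\end{remark}

The constant in Theorem~\ref{thm:convex} is presumably far from the truth. We do not know the smallest possible diameter of a convex tile.

We have not solved Ruziewicz's problem for arbitrary polygons, nor for tiles that are not curved polygons. Our results show what a positive answer with polygons would require. As $d\to0$, the number of reflex corners, the largest number of neighbours of a tile and the ratio $d^2/A$ would all have to tend to infinity. Euler's formula keeps the average number of edges of a tile below $6$, but the proof of Lemma~\ref{lem:labels} needs a bound for every tile.

\begin{thebibliography}{99}
\bibitem{kup} W. Kuperberg, Can the sphere be partitioned into small congruent cells?, question on MathOverflow.
\end{thebibliography}

\end{document}
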